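# Fair Comparisons and Sorting within a Quasi-Polylogarithmic Term of the Information-Theoretic Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$ keys can be sorted with $\lg n!+\exp(O((\log\log n)^3))$ comparisons on average. No algorithm can use fewer than $\lg n!$, and the best published error term was $o(n)$. Our algorithm uses almost perfectly fair comparisons to assign search intervals to half of the keys. It then inserts almost every such key at a moment when its interval has a power-of-two number of gaps.

## 1. Introduction

Let $\bar S(n)$ be the minimum average number of comparisons needed to sort a random permutation of $n$ distinct keys. We write $\lg$ for the binary and $\log$ for the natural logarithm. Every algorithm obeys
$$\bar S(n)\ge \lg n!=n\lg n-1.4426\ldots n+O(\log n),$$
and it is a classical question how closely this bound can be approached [7, §5.3.1].

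Aumüller, Dietzfelbinger, Heuberger, Krenn and Prodinger [1, 2] determined the cost of optimal dual-pivot quicksort exactly. Its leading term is $1.8\,n\log n$. As the number of pivots grows, the optimal coefficient tends to $1/\log2$ [5].

Insertion methods come closer. MergeInsertion of Ford and Johnson [4] and its refinements [6, 3] reach $n\lg n-1.4112n$ up to lower-order terms. Sergeev [10] proved the bound $\lg n!+o(n)$, even for the worst case.

The purpose of this paper is to replace the error term for the average case by one that grows only slightly faster than a power of $\log n$. Two ingredients come from earlier work. Arranging binary searches to run over $2^j$ gaps goes back to [4]. Ordered pairs were used to reshape a search in [6, 10].

## 2. Overview and Results

**Theorem.** *As $n\to\infty$,*
$$\lg n!\le\bar S(n)\le\lg n!+\exp\big(O((\log\log n)^3)\big).$$

The result concerns the average number of comparisons only. Its constants are very large, and we make no claim about running time.

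Put $L=\log n$. Let $\gamma\asymp L^{-A}$ be a power of two, where the constant $A$ is chosen at the end. The symbol $\tilde O$ hides a power of $L$ whose exponent does not depend on $A$. The symbol $O^*$ hides a power of $L$ whose exponent may depend on $A$. We use quantities
$$Q_1=e^{O((\log L)^2)},\qquad Q=e^{O((\log L)^3)},\qquad \Lambda=Q^{20},$$
with sufficiently large implied constants. The norm $\|\cdot\|$ is the $L^2$ norm.

"With high probability" (w.h.p.) means with probability $1-O(n^{-c})$ for any desired constant $c$. If the algorithm cannot continue as described, or exceeds $n^3$ comparisons, it sorts from scratch.

All concentration statements follow from a union bound and Bernstein's inequality for martingales in a Hilbert space [8]. It says that a martingale starting at zero, with increments at most $a$ and total conditional variance at most $v$, stays $O(\sqrt{vL}+aL)$ w.h.p.

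**Part I: Fair Comparisons.** We sort half of the keys recursively and give search intervals to the others. We first spread the lengths of most intervals approximately according to a prescribed law. We then show how to correct the remaining error exactly.

**Part II: Insertion at Deadlines.** As the sorted list grows, each interval reaches a power-of-two number of gaps at some time, its *deadline*. We show that evenly distributed deadlines can be met despite random fluctuations.

**Part III: Sorting.** We divide the key range into quasi-polylogarithmically many cells and apply Part II in each of them.

# Part I: Fair Comparisons

## 3. Probabilistic Model

We assume that the keys are independent and uniform in $[0,1]$. We sort $N-1$ of them, where $N=\lceil n/2\rceil$. These form the *chain*, which has $N$ gaps. The other keys form the *pool*.

**The ideal model.** A pool key may be compared with another pool key or with any real number. The latter is called a *cut*. Given the outcomes, the keys are uniform on a polytope, whose projections are the *ranges* of the keys. We drop a relation $x<y$ once the ranges imply it.

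A key without relations is *free*. It is uniform on an interval $I$, with density $f_I$, and its *phase* is $-\lg|I|\bmod 1$. A set of free keys has *coverage* $\sum f_I$ and *weight* $\sum 1/(N|I|)$. Comparisons preserve the expected coverage.

Our target for the phases is the density $\theta$ of $\lg T\bmod1$, where $T$ is uniform in $[N,2N)$. It has one jump, and its values lie between $0.69$ and $1.39$.

A step is *fair* if both outcomes have probability $1/2$. A *gadget* is a procedure made of fair steps that may *request* free keys with prescribed intervals. We describe gadgets in the *frame* $[0,1]$. An affine map carries them to any other frame.

Suppose the relations form a tree and $y$ is the only key above $x$. Outside the range of $y$, the density of $x$ is that of a free key whose upper endpoint is the mean of $y$, computed with $x$ deleted. The same holds at the lower end. We call such ends *soft*, and the resulting interval the *effective interval* of $x$. Median cuts halve it exactly, as long as they avoid the ranges of the neighbors.

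**The real model.** A cut at $t$ is a comparison with the $j$th chain key, where $j$ is the integer nearest to $Nt$. Writing $j/N$ for that key gives each free key a *nominal* interval. Sometimes we *relabel* a key, that is, we run a gadget as if the key had a slightly different interval.

W.h.p., any $j$ consecutive gaps have total length $j/N+O(L^2\sqrt j/N)$. We assume this. The *bias* of a step is the distance of its probability from $1/2$, given the chain values and all earlier outcomes.

**Lemma 3.1.** *Consider a fair step in a connected group of $b$ keys with ranges at least $\sigma$. If relabeling has moved endpoints by at most $\tau$, its bias is $O(b^4(L^2/\sqrt{N\sigma}+\tau/\sigma))$.*

*Proof.* A linear functional on a convex body in $\mathbb R^b$ has density at most $b$ divided by the length of its range. Divide the line at all endpoints and at the cut. The volume of either outcome is a polynomial in the lengths of the resulting segments.

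The logarithmic derivative with respect to one length is the expected number of keys in that segment divided by its length. A key with range $\sigma'$ contributes $O(b^2/\sigma')$ to this. A segment inside its range changes by $O(L^2\sqrt{\sigma'/N})$ when we pass to real lengths. Moving an endpoint by $\tau$ changes the logarithm of the volume by $O(b^2\tau/\sigma)$. Summing over keys and segments proves the claim. ∎

To *separate* a group, we repeatedly cut at its median the key with the longest range among those that still have relations. If a range falls below $\sigma_0$, we *put aside* the keys of that component. Here $N\sigma_0$ is a sufficiently large power of $L$, depending on $A$.

A key put aside is located in its gap by binary search and is inserted at the very end. It counts $1$ in the weight. Keys declared *waste* get back their nominal intervals and are separated.

**Lemma 3.2.** *If separation reduces the range of $x$ to length $\sigma$, then $x$ is within $O(b^2\sigma)$ of a key to which it was related. If $b=O^*(1)$ and all initial ranges are at least $\ell$, the expected final weight and the expected sum of squared biases are $O^*(1/(N\ell))$.*

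*Proof.* By the density bound, a fair step shrinks any range by a factor of at most $2b$. If a cut of $v$ shrinks the range of $x$, then half of the mass of $v$ lies in that range. Thus the longest range in a remaining relation is $O(b^2\sigma)$, which proves the first claim.

The density bound for differences of keys now shows that length $\sigma$ is reached with probability $O^*(\sigma/\ell)$. Sum over dyadic $\sigma$ and apply Lemma 3.1. The choice of $\sigma_0$ makes real and ideal probabilities comparable. ∎

## 4. Spreading the Intervals

An *atom* is a set of free keys with a common interval. A *strip* is a measure on intervals with phase distribution $\theta$ that is translation invariant over some interval, its *base*. Its constant coverage on the base is its *height*. A procedure *produces* a strip if its ideal expected output dominates that measure.

**Proposition 4.1.** *There is a procedure with expected weight and expected sum of squared biases $\Lambda^{O(1)}$ that leaves all keys free or put aside. W.h.p. it produces at most $Q$ strips with the following properties.*

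*(a) Each strip comes from an atom of some length $\ell$, and its intervals have length at least $\ell/Q_1$. Its keys come from gadget runs on at most $Q_1$ keys, whose real probabilities are $1+O(\Lambda^2/\sqrt{N\ell})$ times the ideal ones.*

*(b) The heights add up to at least $(1-\tilde O(\gamma))N$ outside an exceptional set of at most $Q$ intervals, of total length $\Lambda^{O(1)}/N$. This remains true if each base is shortened by $\ell/Q_1$ at both ends.*

The proof occupies the rest of this section. Let $\delta_*$ be a sufficiently large fixed power of $\gamma$.

### 4.1. Pairs and pivots

*Pair splitting* with parameter $\nu\ge\gamma^{-4}$, a power of two, compares two keys with interval $[0,1]$. It then cuts the larger key $y$ at medians $\lg\nu$ times. This puts $y$ into an interval $[\sqrt{i/\nu},\sqrt{(i+1)/\nu}]$, with midpoint $y_i$ and length $1/(2\nu y_i)$.

The smaller key has effective interval $[0,y_i]$. We halve it until it is free. If $y_i<\gamma$, or if the smaller key falls into the last fraction $\gamma$ of its interval, the pair is waste. Otherwise the two phases are $\pm\lg y_i$.

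**Lemma 4.2.** *For $\delta\le\delta_*$, a gadget on $O(L/(\gamma\delta))$ copies of $[0,1]$ yields w.h.p. a free key with a predetermined interval. This interval has length $\varepsilon\in[\delta^{0.9},\delta^{0.8}]$ and center within $\gamma\delta$ of $1/2$. An expected number $O^*(\sigma/\delta)$ of the keys reach a range of length $\sigma$.*

*Proof.* Compare two keys and cut the larger one at $1/\sqrt2$. With probability $1/8$, two more cuts free the smaller one with interval $[\bar y/2,3\bar y/4]$, where $\bar y=(2+\sqrt2)/4$. The point $1/2$ has relative position $\alpha=6-4\sqrt2$ in this interval.

Ridout's theorem [9] states, in particular, that for algebraic irrational $\alpha$ and $\eta>0$, the distance of $2^s\alpha$ from the integers exceeds $2^{-\eta s}$ for all large $s$. So this distance is at least $1/4$ for some $s$ with $2^{-s}\in[\delta^{0.89},\delta^{0.81}]$.

Halve the key $s$ times towards $1/2$. With probability $2^{-s}$ it reaches an interval $J$ in which $1/2$ has relative position $p\in[1/4,3/4]$. By symmetry assume $p\le1/2$.

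Now compare two keys that have reached $J$, and use $J$ as the frame. Cut the larger key towards $8p/5$ until its absolute length is at most $\gamma\delta$. Then cut the smaller key twice. With probability $\Omega(\gamma\delta/|J|)$ it obtains the interval $[\bar y/2,3\bar y/4]$, where $\bar y$ is now the midpoint of the larger key. This interval has the required center.

Keys become waste as soon as they leave this path, which gives the last claim. ∎

### 4.2. Stars

The *star* with parameter $\delta$ uses the key of Lemma 4.2 as a pivot. Put $k=\lceil L^2/(\gamma^2\delta)\rceil$.

1. Do $k$ times: request a key of length $1$ centered at the current mean of the pivot, and compare it with the pivot. We call these keys *children*.
2. Cut the pivot at medians until its range has length of order $\gamma\delta$.
3. Halve each child in turn down to a fraction $\gamma$ of its effective interval. Keep all pieces except the two extreme ones.
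4. Halve a child next to the pivot further, until it is free or has length $O(\gamma\delta)$. Everything not kept is waste.

All steps are fair. The pivot's density is proportional to $\prod_i|z-a_i|$, where $a_i$ is the far end of child $i$. The sides of the children are fair coin tosses. Hence, w.h.p., the logarithmic derivative of this density is $O(L\sqrt k)$ throughout steps 1 and 2.

Since $\varepsilon^2L\sqrt k=o(\gamma\delta)$, the mean of the pivot moves by $o(\gamma\delta)$ in step 1. The cuts of step 2 differ by $o(\gamma\delta)$ from an equal subdivision. W.h.p. only $O^*(1)$ children remain attached in step 4. If one of these events fails, we put all keys of the star aside.

Thus the effective interval of a child can be coupled within $O(\gamma\delta)$ of
$$[0,Z]\quad\text{or}\quad[Z,1],\qquad Z\text{ uniform on }[\tfrac12-\tfrac\varepsilon2,\tfrac12+\tfrac\varepsilon2],\tag{4.1}$$
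each with probability $1/2$. The index of its piece is uniform and independent.

**Lemma 4.3.** *Run the star in a frame of length $\ell$, with relative relabeling errors at most $\tau=\Lambda/\sqrt{N\ell}$, where $k\tau\le\Lambda^{-1}$. The expected weight and sum of squared biases are $O^*(k\tau^2)$. W.h.p. the sum of the biases before separation is $O^*(k\tau)$.*

*Proof.* Let $w$ be the relative length of the pivot's range, and rescale this range to $[0,1]$. The real and ideal logarithmic densities of the pivot differ by
$$\Delta=O^*\big(kw\tau+(N\ell w)^{-1/2}\big).$$
Indeed, the factor of a distant child has logarithmic derivative $O(w)$ and relative error $O^*(\tau)$. The ideal logarithmic derivative is $O^*(1)$ in total. The $O^*(1)$ nearby children are covered by the second term.

A cut of the pivot has bias $O(\Delta)$, and $\Delta^2=O^*(k\tau^2)$. A step on a child of relative length $\sigma$ has bias
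$$O^*\big(\tau+(N\ell\sigma)^{-1/2}+w\Delta/\sigma\big)=O^*(\tau/\sqrt\sigma).$$
W.h.p., $O^*(k\sigma)$ children reach length $\sigma$. Sum over dyadic $\sigma$. Lemmas 3.1, 3.2 and 4.2 cover the remaining steps. ∎

### 4.3. Growing a cloud

Identify an interval with its pair of endpoints. A *cloud* is a multiple of the uniform measure on a parallelogram of intervals. We measure its dimensions relative to the lengths of these intervals.

Consider an atom of length $\ell$ with $N\ell\ge\Lambda^{10}$ and at least $N\ell/Q$ keys. Relabel its keys by independent intervals from a square of side $\delta_0\asymp\Lambda^3/\sqrt{N\ell}$. Halve them to relative length $\gamma$ and discard the extreme pieces. Tile the resulting parallelograms by squares of side $\gamma\delta_0$. This loses a fraction $O(\gamma)$ of the mass, and the sum of squared biases is $O^*(\Lambda^6)$.

A *move* on a cloud of width $\Omega(\delta)$ runs stars in independent uniform frames from the cloud, shrunk by $O(\gamma\delta)$. All requests are translates of the frame by $O(\gamma\delta)$. We can therefore use a fraction $1-O(\gamma)$ of the mass while requesting at most $1-3\gamma$ times the cloud measure.

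Shrinking the cloud once more absorbs the coupling error in (4.1). The output measure thus dominates $1-O(\gamma)$ times the measure obtained from (4.1) on the shrunken cloud.

A *round* consists of two moves and starts from a square of side $\delta<\delta_*$.

* In the first move, the effective intervals fill a $\delta\times\varepsilon$ rectangle, up to a loss $O(\gamma)$.
* A kept piece $[\alpha,\alpha+\gamma]$ of an interval has $\gamma\le\alpha\le1-2\gamma$. So each piece yields a parallelogram of width $\Omega(\delta)$. Along its long side both endpoints vary by $\Omega(\varepsilon)$, at rates differing by a factor of at most $2$.
* The second move, with the same $\delta$, varies one endpoint independently by $\varepsilon$. Up to a loss $O(\gamma)$, the effective intervals and their pieces now fill parallelograms of width $\Omega(\varepsilon)$ and diameter $O^*(\varepsilon)$.

We tile these by squares of side $\gamma\varepsilon\ge\delta^{0.95}$. Each round multiplies the number of clouds by $O^*(1)$ and divides masses and lengths by $O^*(1)$. After $O(\log L)$ rounds we have at most $Q_1$ squares, with sides in $[\delta_*,\delta_*^{0.8}]$. They carry all but a fraction $\tilde O(\gamma)$ of the mass.

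It remains to serve the requests. Divide a cloud of length $\ell'$ into bins of relative side $\tau=\Lambda/\sqrt{N\ell'}$. Serve a request by relabeling a key from the same bin.

The clouds of a round, including its outputs, have relative area $O^*(\delta^{1.6})$. A bin therefore has mass at least $\Lambda/\delta$, while one star supplies or requests only $O^*(1/\delta)$ keys. The choice of $\delta_0$ gives $k\tau\le\Lambda^{-1}$. By Lemma 4.3, real and ideal probabilities agree up to a factor $1+o(\gamma)$, and concentration shows that supply exceeds demand in every bin.

Each cloud contributes $O^*(\Lambda^2)$ to the weight and to the squared biases.

### 4.4. Mixing the phases

Let $\theta'\ge\theta$ be a majorant with Lipschitz constant $O(1/\gamma)$, maximum at most $1.4$, and integral $1+O(\gamma)$. Consider a final square of side $\delta$, and divide the phase circle into bins of width $\gamma\delta$.

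For uniform $U$, the variables $\pm\lg\sqrt U\bmod1$ have density at least $0.46$. Choose $\nu=O^*(1)$ large. Pair splitting then sends each phase bin at least a quarter of its $\theta'$-mass, whatever the input phase.

Retain this much in each bin, and repeat with the other keys, pairing those with identical intervals. After $O(\log L)$ repetitions, every bin holds a fraction $1-\tilde O(\gamma)$ of its $\theta'$-mass. There are $e^{O((\log L)^2)}$ possible intervals. With $Q_1$ input keys, the unpaired keys are therefore negligible.

The *mixing gadget* halves its inputs to a relative length of order $\gamma\delta$, discards the two extreme pieces, and applies this procedure in every other piece. We run it in random frames from the square, serving requests as before.

Fix the length of the frame. Its center is then uniform over a window that, apart from a fraction $O(\gamma)$ of the mass, is much longer than a piece. Summing over pieces shows that each type of output dominates a translation-invariant measure, away from the outermost fraction $O(\delta)$ of the frame. The total loss is $O(\gamma)$.

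The variation of the frame's length smooths the phase bins. Since $\theta'$ is Lipschitz, the phase density is at least $(1-\tilde O(\gamma))\theta$. We have produced a strip, and Lemma 3.1 gives property (a).

Let $G$ be the sum of the heights obtained from the atom, with bases shortened as in (b), divided by the coverage of the atom. Regard it as a function on the frame $[0,1]$. It has at most $Q_1$ steps, and
$$0\le G\le1+O(\gamma),\qquad \int G\ge1-\tilde O(\gamma).\tag{4.2}$$
We choose all parameters so that $G$ depends only on the dyadic class of $\ell$.

### 4.5. Averaging over atoms

*Proof of Proposition 4.1.* We must turn the integral bound (4.2) into a pointwise bound. Start with the whole pool as a *parent* atom. Apply pair splitting with $\nu$ a large power of $Q_1$, using the mirror image for half of the pairs.

Halve the smaller keys further towards $0$. They then form atoms $y_iJ$, where $J$ runs through the dyadic pieces $[2^{-j-1},2^{-j}]$ and $[1-2^{-j},1-2^{-j-1}]$ of $[0,1-\gamma]$. Apply Sections 4.3 and 4.4 to these atoms. Stop halving at absolute length $\Lambda^{10}/N$. The small neighborhoods of the parent's endpoints affected by this go into the exceptional set.

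Work in the parent's frame and normalize by the number of pairs. At a point $t$, the heights add up to a Riemann sum for $\int_t^1 2G(t/y)\,dy$, where $G$ is now pieced together over the intervals $J$.

Only $y\ge\gamma$ matters, and $G(t/y)$ has $\tilde O(Q_1)$ jumps there. The choice of $\nu$ makes the discretization error $o(\gamma)$. By (4.2), the integral is $2(1-t)-\tilde O(\gamma)$. The mirror image gives $2t-\tilde O(\gamma)$. Thus half of the parent's coverage, less $\tilde O(\gamma)$, becomes strips.

The other keys of the pairs have coverage $2t-O(\gamma)$ and $2(1-t)-O(\gamma)$, respectively. They form the next generation of parents and carry the other half. After $\lg(1/\gamma)$ generations we declare the remaining parents waste.

There are $(\nu L)^{O(\log L)}\le Q$ atoms. Each has coverage at least $N/Q$, and each parent has length at least $1/Q$. Lemma 3.1 and concentration give the stated sizes up to factors $1+O(\gamma)$. Summing the contributions to the weight and the biases finishes the proof. ∎

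## 5. Changing Phases Exactly

This section takes place in the ideal model. A free key with interval $I$ and phase $\varphi$ defines the measure $f_I(t)\,dt\otimes\delta_\varphi$. The *effect* of a gadget is the expected sum of these measures over its outputs, minus the sum over its inputs.

A family of gadget runs has *envelope* $a_\sigma(t)$ if the following holds for dyadic $\sigma$. Among intervals of length of order $\sigma$ containing $t$, the requests have density at most $a_\sigma(t)$ with respect to left endpoint and phase. The outputs have coverage at most $a_\sigma(t)$ per unit of phase.

Put $d(t)=\min(t,1-t)$. All requests $J$ below have distance at least $4|J|$ from $0$ and $1$.

**Lemma 5.1.** *There is a gadget on one given key with interval $[0,1]$ whose effect is $\Psi-f_{[0,1]}\otimes\delta_0$, where $\Psi$ is a function with*
$$|\Psi|=O(1),\qquad|\partial_t\Psi|=O(1/d(t)),\qquad\int\Psi\,d\varphi=1.$$
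*Its envelope, excluding the given key, is $O(\min(1,\sigma/d(t)))$.*

*Proof.* All parameters below are independent and have smooth densities on narrow positive intervals, with $\xi\ll\lambda\ll1$ and $\omega\ll1$.

To *split* a key with effective interval $[a,b]$, request a concentric pivot of length $\omega(b-a)$ with a fresh $\omega$. Compare the two keys and cut the pivot at its median. The pivot's midpoint moves by $(\pm\omega/4+O(\omega^2))(b-a)$, and its length becomes $(\omega/2+O(\omega^2))(b-a)$.

The *contact gadget* for the given key $x$ is as follows.

1. Request keys $y$ and $v$, both centered at $1/2-\xi$, of lengths $\sqrt{6\xi\lambda}$ and $\lambda$. Compare them. If $v<y$, then $y$ has mean exactly $1/2$, and we compare $x$ with $y$.
2. Split $v$ and then cut it at its median. If $x$ was not compared, start again with new requests.
3. Split $x$ until both its ends are soft. Split it once more and cut it at its median.
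4. Separate all components.

Before step 4, each component is a free key, or a pivot with one or two attached keys. It is described by the pivot's endpoints and the far endpoints of the attached keys. We claim that the map from the parameters to this description is a submersion.

* The intervals of $y$ and of $v$ each depend nondegenerately on $(\xi,\lambda)$.
* If $v<y$, the effective endpoints of $v$ are $1/2-\xi-\lambda/2$ and $1/2-\xi\pm\xi\lambda+O(\xi^2)$. Their Jacobian is close to $-1/2$. The case $y<v$ is immediate.
* If a key has two independently varying effective endpoints, these and the new $\omega$ give three independent coordinates at the new pivot.
* If a key remains attached to an older pivot, its far endpoint varies with the newest $\omega$.
* After step 2, the soft end of $x$ is $1/2-\xi$ or $1/2+(3+o(1))\xi$, where $o(1)$ is small with $\omega$ and $\xi/\lambda$. So it varies with $\xi$. Each later soft end varies with its own $\omega$.

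Consequently every pivot in step 3 has independently varying center and length. The last split starts from two independently varying soft ends. This proves the claim, and it also shows that the requests have bounded densities.

Only a bounded number of the most recent parameters are needed. The bounds are therefore uniform after rescaling by the current length $z$ of $x$. A split at length of order $z$ occurs an expected $O(z)$ times, at distance of order $z$ from an end.

The components thus have smooth densities at scale $z$. Separation commutes with translations and dilations. Dilations give a bounded phase density, and translations give the bound on $\partial_t\Psi$. The first part of Lemma 3.2 gives the envelope. The integral of $\Psi$ follows from preservation of coverage. ∎

**Proposition 5.2.** *Let $F(t,\varphi)$ on $(0,1)\times\mathbb R/\mathbb Z$ satisfy*
$$|F|\le1,\qquad|\partial_tF|\le1/d(t),\qquad\int F\,d\varphi=0.$$
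*There is a Poisson family of gadget runs with effect $F+O(n^{-10})$ and envelope $\tilde O(\min(1,\sigma/d(t)))$.*

*Proof.* We use two gadgets. The first is the contact gadget on a requested key. The second compares two requested copies of the frame and separates them. Let $\mu_1,\mu_2$ be their effects integrated over $t$.

We have $\mu_1=g-\delta_0$ with $g$ bounded. Moreover, $\hat\mu_2(j)\ne0$ for $j\ne0$, because the second gadget can output the length $(2+\sqrt2)/8$, whose phase is irrational.

Write $g=p+g'$, where $p$ is a trigonometric polynomial and $\|g'\|_1<1/2$. Convolution by $g'-\delta_0$ is invertible on $L^\infty$ by a geometric series. This inverts $\mu_1$ on all frequencies not occurring in $p$. The finitely many other nonzero frequencies can be inverted using $\mu_2$. Hence
$$\mathcal M_0(w_1,w_2)=\mu_1*w_1+\mu_2*w_2$$
has a bounded right inverse $\mathcal R$ on bounded functions of mean zero. It also annihilates constants.

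Use a smooth partition of unity subordinate to intervals of length comparable to $d(t)$, and rescale. It suffices to treat a Lipschitz function $F$ on a bounded interval, using only a small neighborhood of its support.

Put $J=CL$. Mollifying with convolutions of $J$ boxes, write $F$, up to a negligible error, as a sum of $O(L)$ functions $F_i$ with
$$\|\partial_t^jF_i\|_\infty=O(2^{-i})\,\Gamma^j\quad(j\le J),\qquad\Gamma=CJ^22^i.$$

For $F_i$ we use frames of length about $h$, a power of two with $h\asymp c/\Gamma$ and $c$ small. Run the gadgets with intensity $w(t,\varphi)$, indexed by the center and phase of the frame. The effect is $\mathcal M_0w+\mathcal Ew$. The mean value theorem gives
$$\|\partial_t^j\mathcal Ew\|_\infty=O(h)\|\partial_t^{j+1}w\|_\infty,$$
and $\mathcal Ew$ has mean zero in $\varphi$.

Set $G_0=F_i$ and define
$$w_r=\mathcal RG_r+\|\mathcal RG_r\|_\infty\,\chi_r,\qquad G_{r+1}=-\mathcal Ew_r.$$
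Here $\chi_r(t)$ is a cutoff equal to $1$ on the support of $G_r$, with transition width $O(2^{-i}/J)$. We obtain it from $J$ boxes, so that its derivatives are at most $\Gamma^j$.

Then $w_r\ge0$ and $\mathcal M_0w_r=G_r$. The quantity $\max_{j\le J-r}\Gamma^{-j}\|\partial_t^jG_r\|_\infty$ halves at each step. Thus $\sum_{r<J}w_r=O(2^{-i})$ has effect $F_i$ up to a negligible error.

Its envelope is $2^{-i}\tilde O(\sigma/h)=\tilde O(\sigma)$. Summing over $i$ and undoing the rescaling proves the claim. ∎

Apply the proposition to a constant multiple of $\theta-\Psi$, and scale the intensity accordingly. Together with the contact gadget, this gives the following.

**Corollary 5.3.** *Any free key with interval $I$ can be replaced in expectation by the measure $f_I\otimes\theta$. In the frame $I$, the envelope is $\tilde O(\min(1,\sigma/d(t)))$.*

# Part II: Insertion at Deadlines

## 6. Scheduled Cells

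In this part $[0,1]$ is a rescaled cell of the key range, and $N\le n$ is its number of gaps. All pool keys in it are free, except for at most $B$ keys put aside.

A key $x$ has nominal length $\ell_x$ and density $f_x$. Its *deadline* is the number $T_x\in[N,2N)$ for which its *capacity* $\kappa_x=T_x\ell_x$ is a power of two. Its *class* is $\sigma=\kappa_x/N$.

The *standard measure* has mass $N$ and is defined as follows. Choose $T\in[N,2N)$ and $t\in[0,1]$ uniformly, together with a uniformly shifted dyadic grid with interval lengths $2^j/T$. Take the longest grid interval that contains $t$ and lies in $[0,1]$.

Within a class, the left endpoint $a$ and the deadline have density $\frac12(\mathbf1_{a<\ell}+\mathbf1_{a+2\ell>1})$ for $0\le a\le1-\ell$.

We call the cell *$(c,\beta,B)$-scheduled* if the following conditions hold.

**(S1)** $\big\|\sum_{T_x\le s}f_x-(s-N)\big\|\le B\sqrt N$ for all $s\in[N,2N]$.

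**(S2)** $\big|\sum_x(s-T_x)_+-(s-N)^2/2\big|\le BN$ for all $s\in[N,2N]$.

**(S3)** At most $B^3$ keys have class below $B^2/N$. The others are divided into *regular* and *irregular* keys. For each class $\sigma$, the keys with deadline in any window of length $\lambda\ge B\sqrt{N/\sigma}$ satisfy the following.

* The regular keys lie within $3\sigma$ of an end. The number with left endpoint in any given interval differs from its standard value by at most $\beta^2\sigma\lambda$.
* The irregular keys number at most $L^c\sigma\lambda$ and have coverage at most $\beta\lambda$.

Let $\operatorname{ext}(P)$ denote the number of linear extensions of a partial order $P$.

**Theorem 6.1.** *For every $c$ there is $c'$ with the following property. Let $\beta\le L^{-c'}$, let $B\ge L/\beta$ be polylogarithmic in $n$, and let $N\ge B^{c'}$. A $(c,\beta,B)$-scheduled cell with partial order $P$ can be sorted with at most $\lg\operatorname{ext}(P)+B^{c'}$ comparisons on average.*

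In this part, $O^*$ hides a fixed power of $B$. We first pass to the true values of the chain. Write $|I|$ for true length, and call $T_x^*=\kappa_x/|I_x|$ the *true deadline*.

**Lemma 6.2.** *W.h.p., any $j$ consecutive gaps have true length $j/N+O^*(\sqrt j/N)$. After putting aside $O^*(1)$ short keys, we also have, for all $s$,*
$$\sum_{T_x\le s}(T_x^*-T_x)=O^*(N),\qquad\sum_{T_x\le s}\Big(\frac{\ell_x}{|I_x|}-1\Big)=O^*(1),$$
*and (S1) holds for the true densities with right-hand side $O^*(\sqrt N)$.*

*Proof.* The gap lengths $g_i$ have the uniform prior on the simplex, reweighted by $\prod_x|I_x|/\ell_x$. By Jensen's inequality, the normalizing constant is at least $\exp(-\sum_x1/(N\ell_x))=e^{-O^*(1)}$.

Let $\rho$ be the nominal coverage of the keys of class at least $B^2/N$, and let $\bar\rho$ be its mean. The reweighting factor is at most
$$e^{O^*(1)}\exp\Big(\sum_i g_i(\rho_i-\bar\rho)\Big).$$
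By (S3), $\rho-\bar\rho\le N/4$. Represent the $g_i$ by normalized exponential variables. Jensen's inequality then bounds the second moment of the exponential by $\exp(O(\|\rho-\bar\rho\|^2/N))=e^{O^*(1)}$.

By Cauchy–Schwarz, events of prior probability $\exp(-B^C)$, with $C$ large, remain negligible. In particular, for any fixed function $F$ on the gaps, w.h.p.
$$\sum_i(g_i-1/N)F_i=O^*(\|F-\bar F\|/\sqrt N).$$

Indicator functions give the first claim. Now put aside the keys that are too short for their relative length error to be small. Expand the two sums in $(|I_x|-\ell_x)/\ell_x$. The linear terms are bounded using (S1) and the last display. The quadratic terms are bounded using $\sum_x1/(N\ell_x)=O^*(1)$.

The same length estimate and (S3) give the last claim. ∎

Let $D$ be a large power of $L$, depending on $c$, and assume $\beta\le D^{-14}$. Let $M$ be a power of two that is a sufficiently large power of $B$. The factors hidden by $O^*$ will not depend on $M$. Put
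$$q=D^6M\sqrt N,\quad H=Mq,\quad q_\sigma=q\max(1,D^{-5}\sigma^{-1/2}),\quad H_\sigma=Mq_\sigma.$$
Thus $q_\sigma\ge DM\sqrt{N/\sigma}$. A class is *large* if $\sigma\ge D^{-10}$ and *active* if $H_\sigma\le N/D^4$. A key is *controlled* if its class is active and $T_x\in[N+2H_\sigma,2N-2H_\sigma]$.

The *deficit* of a key is its capacity minus the current number of gaps in its interval. A *halving step* splits off exactly $\kappa/2$ gaps, on a randomly chosen side, with one comparison. If the key lies there, it is inserted by binary search; we call this an *exact* insertion. Otherwise it keeps the remaining interval, with capacity $\kappa/2$ and unchanged deficit.

**Strategy "Deadline".** *A clock $s$ runs from $N$ to $2N$.*

1. *A controlled key draws $U$ uniformly from $[1,2]$. It is called at the last multiple of $\beta q_\sigma$ before $T_x-Uq_\sigma$. Keys of one class called together form a batch.*
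2. *When a key is called, let $d$ be its deficit divided by $\ell_x$. Choose $i$ with $2^id\in[\frac23H_\sigma,\frac43H_\sigma)$ and make up to $i$ halving steps. A key that is not yet inserted waits.*
3. *After all other operations at a given time, a waiting key with deficit at most $20M\sqrt\kappa$ makes another halving step. If $\kappa\le(100M)^2$, it is inserted directly instead. This is repeated while some key is eligible. At time $2N$ all waiting keys are inserted.*
4. *Keys of inactive classes are inserted at their deadlines. The other uncontrolled keys are inserted at the times specified next.*

Imagine that $d$ were uniform in $[q_\sigma,2q_\sigma]$, and that a key waited, with probability $2^{-i}$, for exactly $2^id$. Its expected insertion time would be its deadline. We call this behavior the *baseline*.

For uniform deadlines, the controlled keys would then be inserted at rate $1$, except for a shortfall of mass $2H_\sigma$ near each end of the clock interval. The uncontrolled keys fill these shortfalls in the order of their deadlines. The complete baseline thus has rate exactly $1$. Compared with insertion at the deadlines, it moves mass $O(q_\sigma)$ across any given time.

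## 7. Stability of the Strategy

We now use true coordinates and condition on the initial chain. Let $h_s(J)$ be the current number of gaps in $J$ minus $s|J|$. For an inserted key, let $f$ be the uniform density on the interval of its final binary search, and let $X$ be its value. Write
$$h_s=G_s+u_s,\qquad u_s=\sum_{\rm inserted}f-(s-N),\qquad G_s=h_N+\sum_{\rm inserted}(\delta_X-f).$$

Our goal is to maintain
$$\|u_s\|\le M\sqrt N.\tag{7.1}$$
We stop the process at its first violation. Until then, concentration and Lemma 6.2 give
$$|G_s(J)|=O^*(\sqrt{N|J|}),\qquad|h_s(J)|\le2M\sqrt{N|J|}\qquad\text{for }N|J|\ge M^2.\tag{7.2}$$

Hence called keys have $d\asymp q_\sigma$. At one clock time, the interval of a waiting key gains at most $8M\sqrt\kappa$ gaps. Its deficit therefore stays positive, and all halving steps are possible.

Two further facts will be used. Under halving steps, both the current density of a key and its current true deadline $T^*=\kappa/|J|$ are martingales. An exact insertion at time $r$ satisfies
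$$T^*=r+\langle h_r,f\rangle.\tag{7.3}$$

Let $K_{\sigma,r}$ be the operator $v\mapsto\int f_I\langle v,f_I\rangle$, integrated over the standard intervals of class $\sigma$ and deadline $r$. Let $\chi_\sigma(r)$ indicate whether controlled keys of class $\sigma$ are being called at time $r$. In the averages below, $u_r$ is taken at the start of the corresponding batch.

**Lemma 7.1.** *W.h.p., $u_s=v_s+F_s$, where $\|F_s\|=\tilde O(M\sqrt N/D)$ and*
$$v_s=\sum_\sigma\frac1{H_\sigma}\int_{s-H_\sigma}^s\chi_\sigma(r)K_{\sigma,r}u_r\,dr.$$

*Proof.* Up to a martingale of norm $O^*(\sqrt N)$, the function $u_s+(s-N)$ is the initial coverage of the keys called or inserted so far, minus the current coverage of the waiting keys.

By (S1) and (S3), baseline behavior would give $\|u_s\|=\tilde O(\sqrt\beta\,q)$. The irregular keys contribute at most this much in the actual process as well, since $\|g\|^2\le\|g\|_\infty\|g\|_1$. It remains to compare the regular waiting keys with the baseline.

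Group the intervals of a batch into bins of width $\beta\sigma$. By (S3) and concentration, the differences $T_x-r$ in a bin are uniform on $[q_\sigma,2q_\sigma]$ up to error $O(\beta)$. Moreover, $d=T_x-r-e$, where
$$e=\langle u_r,f_x\rangle+O^*(\sqrt{N/\sigma})+\tilde O(\beta q_\sigma)=O(q_\sigma/D).$$
Within a bin, $\langle u_r,f_x\rangle$ varies by $O(\sqrt\beta M\sqrt{N/\sigma})$.

The probability of a scheduled wait longer than $y$ is
$$p(e,y)=\frac1{q_\sigma}\int_{q_\sigma-e}^{2q_\sigma-e}2^{-i(d)}\,\mathbf1[2^{i(d)}d>y]\,dd.$$
We have $2^i=M$ near the lower limit and $2^i=M/2$ near the upper limit. Therefore
$$p(e,y)-p(0,y)=-\frac e{H_\sigma}\mathbf1[y<H_\sigma],\tag{7.4}$$
except when $|y-H_\sigma|\le M|e|$, where the difference is $O(|e|/H_\sigma)$. Summing (7.4) over batches gives $v_s$. The exceptional lags contribute $O(M\sqrt N/D)$ per class.

Two approximations remain to be justified. First, the random choices of sides place the waiting interval uniformly among $2^i$ disjoint positions. These miss a fraction $O(H_\sigma/N)$ of the original interval. The resulting error has norm $O(q_\sigma\sqrt{\sigma H_\sigma/N})=O(M\sqrt N/D)$.

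Second, by (7.2), the actual wait of a key that ends with length $\sigma'$ differs from $2^id$ by $O(H_\sigma^2/N+M\sqrt{N/\sigma'})$. Differences of order $(\beta+H_\sigma/N)H_\sigma$ are covered by the errors already listed.

A key reaches length $\sigma'$ with probability $O(\sigma'/\sigma)$. So the keys affected at time $s$ by a larger difference have coverage $\tilde O(\sqrt{N/\sigma'})$ and total mass $\tilde O(M\sqrt{N\sigma'})$, up to martingale errors. Their norm is $O^*(\sqrt{MN})$.

Finally, $\sqrt\beta\,q\le M\sqrt N/D$, and there are $O(L)$ classes. ∎

Lemma 7.1 does not damp constant functions. A conservation law controls them instead. Put $m_r=\int u_r$.

**Lemma 7.2.** *Suppose $\|u_r\|=\tilde O(M\sqrt N/D)$ for $r\le N+5H$. Then w.h.p., for $N+5H\le s\le2N-5H$,*
$$\int_0^H(1-y/H)\,m_{s-y}\,dy=\tilde O(HM\sqrt N/D).$$

*Proof.* Call a term *negligible* if it satisfies this bound. Since $HM\sqrt N=D^6M^3N$, terms $O^*(M^2N)$ are negligible. Sums below run over the keys inserted by time $s$, with $r_x$ the insertion time, unless stated otherwise. W.h.p., $\sum\|f\|^2=O^*(N)$.

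We first show that
$$\sum\langle h_{r_x},f\rangle=\int_N^sm_r\,dr+\text{negligible}.\tag{7.5}$$
The function $u$ jumps by $f$ at an insertion and otherwise decreases at rate $1$. Computing the change of $\|u\|^2$ gives (7.5) with $u$ in place of $h$.

For $G$, summation by parts gives
$$\sum\langle G,f\rangle=\langle G_s,u_s\rangle-\sum\langle\delta_X-f,u\rangle.$$
The last sum is a martingale with variance $O^*(M^2N^2)$ and increments $O^*(N)$.

To bound $\langle G_s,u_s\rangle$, let $Y$ be the current coverage of the keys with $T_x\le s$, minus $s-N$. An inserted key keeps its density $f$ in this sum. Both $Y$ and $G$ are martingales, and they never jump together. Hence $\langle G,Y\rangle$ is a martingale. By Lemma 6.2 it starts at $O^*(N)$, and its variance is $O^*(N^2)$.

The difference $u_s-Y$ involves $\tilde O(\sigma q_\sigma)$ keys of class $\sigma$. By (7.2), its pairing with $G_s$ is $O^*(q\sqrt{MN})$, which is negligible. This proves (7.5).

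On the other hand,
$$\int_N^sm_r\,dr=\sum(s-r_x)-(s-N)^2/2.$$
Use (7.3) for the controlled keys. Only $O^*(M^2)$ of them are inserted inexactly, and each contributes an error $O(N)$. The integral of $m$ cancels, leaving
$$\sum_{\rm controlled}(s-T^*)+\sum_{\rm others}(s-r_x)=\frac{(s-N)^2}2+\sum_{\rm others}\langle h_{r_x},f\rangle+\text{negligible}.$$

The last sum is negligible, for the following reasons.

* Inactive classes have $\sqrt{N\sigma}=O(D^5M^2)$, and each contributes $\tilde O(MN\sqrt{N\sigma})$.
* An active class that is not large contributes $\tilde O(\sigma H_\sigma M\sqrt{N/\sigma})=\tilde O(HM\sqrt N/D^5)$.
* The large classes are covered by the hypothesis.

Write the first sum as the sum of $s-T^*$ over all called keys, plus $\sum_{\rm waiting}(T^*-s)$. In the sum over called keys we may replace $T^*$ by $T_x$. This uses Lemma 6.2 and the martingale property, with total variance $\tilde O(NqH)$.

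For uniform deadlines, the baseline satisfies the resulting identity exactly, because its insertion rate is $1$. For the actual deadlines it does so up to $O^*(N)+\tilde O(\beta qH)$, by (S2) and (S3). Thus $\sum_{\rm waiting}(T^*-s)$ differs negligibly from its baseline value.

Classes that are not large contribute only $\tilde O(qH/D^{10})$ to this quantity. For the large classes, integrate (7.4) over the remaining waiting time. The difference from the baseline is $-\int_0^H(1-y/H)m_{s-y}\,dy$. The errors are those of Lemma 7.1, multiplied by $O(H)$. ∎

**Lemma 7.3.** *W.h.p., $\|u_s\|=\tilde O(M\sqrt N/D)$ throughout. In particular, (7.1) is never violated.*

*Proof.* Fix a time $s_*$ and put $K=\sum_\sigma K_{\sigma,s_*}$. This operator averages over a random partition of $[0,1]$, so it is symmetric and Markov.

Its kernel is at least $1/2$ when $t,t'\in[a,1-a]$ and $|t-t'|\le a/8$, for any fixed small $a$. The large classes suffice for this bound. Near $0$, the kernel is $\Omega(1/t)$ for $t\le t'\le8t$, and similarly near $1$. These bounds imply
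$$\operatorname{Var}(V)=O(\langle V,(1-K)V\rangle).\tag{7.6}$$
Indeed, the first bound controls the variance on the middle of the interval. For the ends, integrate $V(t)^2\le2(V(t)-V(zt))^2+2V(zt)^2$ and average over $z\in[4,8]$. The last term contributes at most half of the squared norm and can be absorbed.

Put $y_r=e^{-(s_*-r)D^2/N}v_r$, and let $V^\pm(t)=\sup_{r\le s_*}(\pm y_r(t))_+$. Lemma 7.1 gives
$$y_r=\sum_\sigma\frac1{H_\sigma}\int_{r-H_\sigma}^r\chi_\sigma K_{\sigma,s_*}y_{r'}\,dr'+E_r,\qquad|E_r|\le E,\tag{7.7}$$
where $E$ does not depend on $r$ and $\|E\|=\tilde O(M\sqrt N/D)$.

To see this, note that $K_{\sigma,r}F$ is $O(\|F\|/\sqrt\sigma)$ and is supported within $3\sigma$ of the ends. Only times $r\ge s_*-NL^2/D^2$ matter. For these, replacing $K_{\sigma,r}$ by $K_{\sigma,s_*}$ gives the same bound with $\|F\|$ replaced by $O(LM\sqrt N/D)$.

Let $R=\max\|V^\pm\|$, attained by $V=V^+$, say. Suppose that $R$ exceeds a large constant times both $\|E\|$ and the bound of Lemma 7.2 divided by $H$. Call a function *small* if its norm is an arbitrarily small constant times $R$.

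By (7.7), $V^\pm\le KV^\pm+E$. Multiplying by $V^\pm$ and using (7.6) shows that both functions are constant up to small errors. In particular, $V$ equals $R$ up to a small error.

Let $K_0$ be the part of $K$ from the large classes. Let $\chi$ be their common calling indicator, and put $Z_r=V-\chi(r)y_r\ge0$. Equation (7.7) gives
$$\min(Z_r,V-y_r)\ge\frac1{3H}\int_{r-H}^rK_0Z_{r'}\,dr'-E',\tag{7.8}$$
with $E'$ small and independent of $r$. At times with $\chi=0$, this uses $Z_r=V$ and the bound $Z\le2R$, which holds up to a small error.

For any $r$, consider the windows of length $H$ ending at $r-10H$ and at $r-20H$. One of them precedes time $N$ or is covered by Lemma 7.2. In either case, the average of $\int Z$ over that window is $\Omega(R)$. Since $\|Z\|\le2R$, the same is true of the integral over $[a,1-a]$, for a small constant $a$.

Iterate (7.8) a sufficiently large constant number of times. The iterated kernel is bounded below between any two points of $[a,1-a]$, and between that window and $r$. Hence $V-y_r\ge\Omega(R)$ on $[a,1-a]$, up to a small error independent of $r$. But $\inf_r(V-y_r)=0$ wherever $V>0$, a contradiction.

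For $s_*\le N+5H$ this argument does not need Lemma 7.2. It therefore establishes the hypothesis of that lemma first, and then applies to all $s_*$. A single insertion changes $\|u\|$ by $O^*(\sqrt N)$, so (7.1) cannot be violated. ∎

*Proof of Theorem 6.1.* Every controlled key uses at most $\lg\kappa_x$ comparisons.

An uncontrolled active key is inserted among at most $\kappa_x(1+O(H_\sigma/N))$ gaps. Choose the deeper leaves of its search tree at random. Its expected excess over $\lg\kappa_x$ is then $O(H_\sigma/N)$, and there are $\tilde O(\sigma H_\sigma)$ such keys per class. Inactive keys and keys put aside number $M^{O(1)}$ and cost $O(L)$ each.

The expected cost is therefore $\sum_x\lg(T_x\ell_x)+M^{O(1)}$.

Let $m=N+O^*(\sqrt N)$ be the number of pool keys. Integrating by parts twice and using (S2) gives
$$\sum_x\lg T_x=\lg\big(N(N+1)\cdots(N+m-1)\big)+O^*(1).$$
Under the uniform prior on the gaps,
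$$\operatorname{ext}(P)\ge N(N+1)\cdots(N+m-1)\;\mathbb E\prod_x|I_x|.$$
Jensen's inequality bounds the expectation below by $e^{-O^*(1)}\prod_x\ell_x$. The theorem follows. ∎

# Part III: Sorting

## 8. Choosing the Cells

We return to the whole chain and run Proposition 4.1. Let $W$ be the resulting weight and $\rho$ the nominal coverage of the keys not put aside.

**Lemma 8.1.** *We have $\mathbb E\|\rho-N\|^2\le N\Lambda^{O(1)}$.*

*Proof.* Compare the real law of the outcomes with their law for an equally spaced chain. The likelihood ratio is $\mathcal L=\mathbb E_g\prod_x|I_x|/\ell_x$, where the expectation is over the gap lengths.

All our bias bounds also hold for an equally spaced chain. The chain rule for relative entropy therefore gives $\mathbb E\log\mathcal L\le\Lambda^{O(1)}$. Keys put aside contribute $O(L)$ each.

For a lower bound on $\mathcal L$, change the law of the gaps to the Dirichlet law with parameters $1+G_i$, where $\sum G_i=0$ and $|G_i|\le1/2$. Its relative entropy is $O(N\|G\|^2)$. Under this law,
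$$\mathbb E\log(|I_x|/\ell_x)\ge\log(1+\langle G,f_x\rangle)-O(1/(N\ell_x)).$$
Jensen's inequality yields
$$\log\mathcal L\ge\langle G,\rho\rangle-\langle G^2,\rho\rangle-O(N\|G\|^2+W).$$

W.h.p., every window of length $\sigma\ge\sigma_0/L^2$ contains $O(N\sigma+L)$ keys, and thus $\rho=\tilde O(N)$. Take $G$ to be $\rho-\bar\rho$ divided by $N$ and by a sufficiently large power of $L$. This gives
$$\|\rho-\bar\rho\|^2/N\le\tilde O\big((\log\mathcal L)_++W\big).$$
The negative part of $\log\mathcal L$ has expectation at most $1$. Finally, $|\bar\rho-N|\le W+2$. ∎

Subdivide $[0,1]$ dyadically, rounding to the chain, until each cell $C$ is either *good* or has fewer than $B^{c'}$ gaps. The value $B=O^*(1)$ is fixed below. A cell is good if it has at least $B^{c'}$ gaps and satisfies these conditions.

1. It avoids the exceptional set.
2. Its length is at most $\ell/\Lambda^3$ for every atom of length $\ell$ whose strips meet it.
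3. The keys that meet it and are no longer than it have weight at most $1/2$.
4. $\int_C(\rho-N)^2\le N$.

At each level, the number of cells violating one of these conditions is $\Lambda^{O(1)}+O(W+\|\rho-N\|^2/N)$. The expected number of cells is therefore $\Lambda^{O(1)}$.

Halve every key until it fits into one cell, putting it aside at length $\sigma_0$. W.h.p. this adds $O^*(1)$ per boundary to the weight and to the squared biases. Put aside the keys in cells that are not good. There are $O^*(1)$ of them per cell.

Now rescale a good cell, and let $N$ again denote its number of gaps. By condition 2, halving turns each strip into a multiple of the standard measure. Select keys at random so that their ideal intensity is exactly $1-\gamma'$ times the standard measure, with $\gamma'=\tilde O(\gamma)$. We call them *standard keys*; all other keys in the cell are waste. The following properties hold w.h.p., simultaneously for all possible cells.

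**(C1)** Each run of the mixing gadget contributes $O(L)$ standard keys. The real intensity in class $\sigma$ has relative error $O^*((N\sigma)^{-1/2})$.

This follows from condition 2, Proposition 4.1(a) and Lemma 3.1.

**(C2)** The waste has coverage $\tilde O(\gamma)N$, and $\tilde O(N\sigma)$ waste keys have class $\sigma$.

For the coverage, count the keys whose values lie in a window of length $\sigma$. All but $\tilde O(\gamma)N\sigma$ of them are standard. For the second claim, use condition 3 and the fact that keys halved to fit lie within $O(\sigma)$ of an end.

**(C3)** The total coverage differs from $N$ by $O^*(\sqrt N)$ in norm.

This follows from condition 4 and concentration for the last halvings.

## 9. Preparing a Cell

**Proposition 9.1.** *There is an absolute constant $c$ such that, w.h.p., a good cell can be made $(c,\gamma^{1/5},B)$-scheduled with $B=O^*(1)$. The expected sum of squared biases and the number of keys put aside are $O^*(1)$.*

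*Proof.* Apply Corollary 5.3 to every waste key. Normalize envelopes by dividing by $N$. By (C2), the total envelope satisfies
$$a_\sigma(t)=\tilde O(\gamma),\qquad\int a_\sigma=\tilde O(\sigma).\tag{9.1}$$
We omit runs in frames shorter than $\sigma_0$. We stop runs that reach this length and put their keys aside. By (9.1), this affects $O^*(1)$ keys.

*Serving the requests.* Set apart a random fraction $\sqrt\gamma$ of the standard keys as a reserve. Divide it into $O(L^2)$ parts, one for each class and each of the $O(L)$ rounds used below. Each reserve key carries its dyadic grid.

For a request $J$ of class $\sigma$, let $J^+$ be the interval whose second quarter is $J$. It lies in the cell. Divide such intervals into bins according to left endpoint and deadline. Choose the bins so that the expected number of reserve keys whose value lies in one of their own grid intervals belonging to the bin is a large fixed power of $L$. The relative side of a bin is $O^*((N\sigma)^{-1/2})$.

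To serve $J$, halve the appropriate reserve keys as long as they could still lie in a grid interval from the bin of $J^+$. Take a key that does, and cut it at the right and then the left endpoint of $J$. Both cuts have bias $O^*((N\sigma)^{-1/2})$, and they succeed with probability close to $1/4$. Upon failure, take the next key.

By (9.1), the expected demand in a bin is a fraction $\tilde O(\sqrt\gamma)$ of the supply. A single run makes $\tilde O(1)$ requests. So w.h.p. all requests are served exactly.

A request of class $\sigma$ creates $\tilde O(\sigma'/\sigma)$ reserve pieces of each class $\sigma'\ge\sigma$. Summing with (9.1) gives $\tilde O(N\sigma')$ pieces of class $\sigma'$. The total weight remains $\tilde O(1)$, and the sum of squared biases is $O^*(1)$.

*Condition (S3).* The regular keys are the standard keys outside the reserve. They satisfy (S3) by (C1) and concentration, because $\sqrt\gamma=o(\gamma^{2/5})$.

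The gadget outputs satisfy the irregular bounds by (9.1). The reserve pieces have coverage $\tilde O(\sqrt\gamma)\lambda$ in a window of length $\lambda$.

Their number is $\tilde O(\sigma'\lambda)$. Indeed, the requests of class $\sigma$ have deadline density $\tilde O(\sigma)$. The pieces created by each are spread over a time window of length between $\sqrt{N/\sigma}$ and $O^*(\sqrt{N/\sigma})$. So one request contributes $O^*(1)+\tilde O(\sigma'\lambda/\sqrt{N\sigma})$ pieces to the given window. Concentration applies because $N\sigma\ge N\sigma_0$ and $\lambda\ge B\sqrt{N/\sigma'}$.

*Condition (S1).* In ideal expectation, Corollary 5.3 gives the waste uniform deadlines at every position. The standard keys have this property too. Their combined coverage is $N+O^*(\sqrt N)$ in norm, by (C1) and (C3).

In class $\sigma$, real probabilities and rounding cause relative errors $O^*((N\sigma)^{-1/2})$. Rounding and the serving cuts move deadlines by $O^*(\sqrt{N/\sigma})$. By (9.1), these errors have norm $O^*(\sqrt N)$. The martingale errors have the same bound, since $\sum_x\|f_x\|^2=\tilde O(N)$. This proves (S1).

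*Condition (S2).* Put $\Delta_0(s)=\#\{x:T_x\le s\}-(s-N)$. Condition (S2) asks for a bound on the integrals of this function. We obtain it in $O(L)$ rounds.

Let $\alpha_0=1$ and $\alpha_i=\gamma2^{-i}$ for $i\ge1$. Suppose that the uncorrected error satisfies $|\Delta_i|\le B_0\sqrt{\alpha_iN}$, with $B_0=O^*(1)$. For $i=0$ this follows from (S1). Put
$$\lambda_i=B_0\sqrt{\alpha_iN}/\alpha_{i+1}.$$

Average $\Delta_i$ over windows of length $\lambda_i$, and multiply by a cutoff of width $\lambda_i$ that vanishes at $N$ and $2N$. Call the result $\tilde\Delta_i$. Its derivative has integral zero and size $O(\alpha_{i+1})$. Moreover,
$$\sup_s\Big|\int_N^s(\Delta_i-\tilde\Delta_i)\Big|=O(\lambda_iB_0\sqrt{\alpha_iN})=O^*(N).$$

Use Proposition 5.2 to add the deadline density $-\tilde\Delta_i'$ uniformly in $t$. Serve its requests from a fresh part of the reserve. Its envelope is $\tilde O(\alpha_{i+1})$ pointwise, with integral $\tilde O(\alpha_{i+1}\sigma)$.

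Let $\Delta_{i+1}$ be the actual change in the counting function minus the ideal change. The error estimates used for (S1) give
$$|\Delta_{i+1}|=O^*(\sqrt{\alpha_{i+1}N}+1),$$
with a factor that does not depend on $B_0$. So the induction continues for a suitable $B_0$.

We stop when $\lambda_i>N/10$. At that point $\Delta_i=O^*(1)$. Adding the contributions of all rounds proves (S2). Conditions (S1) and (S3) persist, because the added envelopes satisfy (9.1). ∎

## 10. Main Result

**Theorem 10.1.** *The minimum average number of comparisons for sorting $n$ keys is*
$$\bar S(n)=\lg n!+R(n),\qquad0\le R(n)\le\exp\big(O((\log\log n)^3)\big).$$

*Proof.* Take $c$ from Proposition 9.1 and $c'$ from Theorem 6.1. Choose $A$ so large that $\gamma^{1/5}\le L^{-c'}$ and all fractions $\tilde O(\gamma)$ and $\tilde O(\sqrt\gamma)$ above are sufficiently small. Then choose $B$.

Sort $\lceil n/2\rceil-1$ keys optimally. Apply Proposition 4.1, choose the cells, and prepare each good cell. Let $P$ be the partial order known at this point.

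Given the outcomes, the input is a uniform linear extension of $P$. Thus $\lg n!$ is the entropy of the outcomes plus $\mathbb E\lg\operatorname{ext}(P)$. A comparison with bias $b$ has entropy at least $1-4b^2$.

Hence the expected number of comparisons so far is at most
$$\lg n!-\mathbb E\lg\operatorname{ext}(P)+R(\lceil n/2\rceil-1)+\Lambda^{O(1)}.$$
The last term accounts for all squared biases and for locating the keys put aside.

The order $P$ is the ordinal sum of the orders in the cells. By Theorem 6.1, sorting the good cells costs at most $\lg\operatorname{ext}(P)$ plus $O^*(1)$ per cell on average. The remaining keys put aside cost $O(L)$ each. The expected numbers of cells and of such keys are $\Lambda^{O(1)}$, and the failure events contribute $o(1)$. Therefore
$$R(n)\le R(\lceil n/2\rceil-1)+\Lambda^{O(1)}.$$

Iterating $O(\log n)$ times gives the upper bound. Fixing the best outcome of the algorithm's random choices gives a deterministic decision tree with no larger average cost. The lower bound is the entropy bound. ∎

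We do not know whether $R(n)$ is bounded, or whether a comparable bound holds in the worst case.

## References

[1] M. Aumüller, M. Dietzfelbinger, C. Heuberger, D. Krenn, H. Prodinger. Counting zeros in random walks on the integers and analysis of optimal dual-pivot quicksort. arXiv:1602.04031.

[2] M. Aumüller, M. Dietzfelbinger, C. Heuberger, D. Krenn, H. Prodinger. Dual-pivot quicksort: optimality, analysis and zeros of associated lattice paths. arXiv:1611.00258.

[3] S. Edelkamp, A. Weiß, S. Wild. QuickXsort – a fast sorting scheme in theory and practice. arXiv:1811.01259.

[4] L. R. Ford, S. M. Johnson. A tournament problem. *Amer. Math. Monthly* 66 (1959), 387–389.

[5] C. Holmgren, J. Ischebeck, D. Krenn, F. Lesny, R. Neininger. Probabilistic analysis of optimal multi-pivot QuickSort. arXiv:2503.22334.

[6] K. Iwama, J. Teruyama. Improved average complexity for comparison-based sorting. arXiv:1705.00849.

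[7] D. E. Knuth. *The Art of Computer Programming, Vol. 3: Sorting and Searching*, 2nd ed. Addison-Wesley, 1998.

[8] I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22 (1994), 1679–1706.

[9] D. Ridout. Rational approximations to algebraic numbers. *Mathematika* 4 (1957), 125–131.

[10] I. S. Sergeev. On the upper bound of the complexity of sorting. *Comput. Math. Math. Phys.* 61 (2021), 329–346. See also ECCC TR20-096.
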